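\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\bF}{\mathbb F}
\newcommand{\bI}{\mathbb I}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
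\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\RG}{R\Gamma}
\newcommand{\virt}{\mathrm{virt}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}
\title{The Pandharipande--Thomas rationality conjecture in equivariant K-theory, for all curve classes on families of projective 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\to B$ be a smooth projective family of complex 3-folds, acted on by a linear algebraic group $G$. We prove that, in every curve class, the K-theoretic descendent series of stable pairs is a rational function with coefficients in the integral $G$-equivariant Grothendieck group of the Chow variety, and satisfies a functional equation under $q\mapsto q^{-1}$. The conjectures of Pandharipande and Thomas on rationality, poles and symmetry follow, with coefficients in rational Chow groups. Anderson and Joyce had proved rationality in homology for superpositive classes. We construct commuting Hecke operators on the coherent cohomology of the stable pair spaces, and show that this cohomology is the local cohomology of a finitely generated complex of modules.
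\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s1}

Throughout, $\rho:X\to B$ is a smooth projective morphism with connected 3-dimensional fibres, $B$ is a smooth quasi-projective complex variety, and $G$ is a linear algebraic group acting compatibly on $X$ and $B$. For $B$ a point, Anderson and Joyce \cite{AnJo} proved that descendent series of stable pairs are rational in \emph{superpositive} curve classes, those whose effective summands all have positive anticanonical degree. We prove a rationality theorem in equivariant K-theory, with no condition on the class.

\begin{dfn}\label{d11}
Fix an equivariant embedding $X\subset\bP^N\times B$ (see \cite{Brio}) and a degree $D>0$. After composing with a Veronese embedding and rescaling $D$, we assume that a general hyperplane contains no curve of degree $\le D$ lying in a fibre of $\rho$. This is possible because such curves form a bounded family in $\bP^N$, and each imposes more than $a$ conditions on hypersurfaces of degree $a$.

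A \emph{curve class} $\beta$ is a $G$-invariant open and closed subset $Z$ of the relative Chow variety of effective 1-cycles of degree $D$, on which $c_1(T_{X/B})\cdot z$ has a constant value $d_\beta$. With its reduced structure, $Z$ is projective over $B$. Write $m(\beta)$ for the largest multiplicity of a component of a cycle in $Z$. If $B$ is a point, any effective class in $H_2(X,\Z)$ fixed by $G$ gives an example.
\end{dfn}

\begin{dfn}
A \emph{stable pair} \cite{PaTh1} on a fibre of $\rho$ is a morphism $\cO\to F$ to a pure 1-dimensional sheaf, whose cokernel has finite length. Let $P_n$ be the moduli scheme of stable pairs with $\chi(F)=n$ and cycle in $Z$. It is projective over $B$ and empty for $n\ll0$. It has a virtual class $[P_n]_\virt$ of relative dimension $d_\beta$, and a virtual structure sheaf $\cO^\virt_{P_n}$. Write $\bI=[\cO\to\bF]$ for the universal complex, in degrees $0,1$, and $\pi:(P_n)_{\rm red}\to Z$ for the cycle map.

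If $B$ is a point and $\eta\in H^*(X,\Q)$, let $\tau_k(\eta)$ be the pushforward of $\eta\cup\ch_{2+k}(\bF)$ to $P_n$. For $\tau=\prod_i\tau_{k_i}(\eta_i)$ put $PT_\beta(\tau,q)=\sum_nq^n\int_{[P_n]_\virt}\tau$.
\end{dfn}

The following conjecture comes from \cite{PaTh2,Pand1}. We letter its parts as in \cite[Conj.~1.3]{AnJo}. For the setting of families see \cite{Pand2}.

\begin{conj}\label{conj}
Let $B$ be a point.

\noindent{\bf(a)} $PT_\beta(\tau,q)$ is the Laurent expansion of a rational function.

\noindent{\bf(b)} Its nonzero poles are roots of unity.

\noindent{\bf(c)} $PT_\beta(\tau,q^{-1})=(-1)^{\sum k_i}q^{-d_\beta}PT_\beta(\tau,q)$.

\noindent{\bf(d),(e),(f)} The same three statements hold in $G$-equivariant cohomology.
\end{conj}

Rationality and symmetry for Calabi--Yau 3-folds are due to Bridgeland \cite{Brid} and Toda \cite{Toda1}. Pandharipande and Pixton proved rationality for toric 3-folds and many complete intersections \cite{PaPi1,PaPi2}. Pardon \cite{Pard} treated primary insertions for families with nef anticanonical bundle, and Schimpf \cite{Schi} proved all three statements for local curves. For superpositive classes, \cite{AnJo} proves (a),(b),(d),(e), and Karpov and Moreira \cite{KaMo} prove (a)--(c) when $h^{p,0}(X)=0$ for $p>0$. In K-theory, rationality is predicted by the membrane conjectures of Nekrasov and Okounkov \cite{NeOk}, and Smirnov \cite{Smir} proved it for the capped one-leg descendent vertex.

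\begin{dfn}
Let $x_1,\ldots,x_m:B\to X$ be equivariant sections, and $L$ an equivariant line bundle on $X$. An \emph{insertion} is an expression
\[
\Theta(I)=E(I)\otimes\det R\rho_*(I\otimes L),
\]
where $E(I)$ is a finite tensor product of derived exterior powers of the complexes $x_i^*I$ and $x_i^*I^\vee$. By Serre duality $\Theta^\dagger(I)=\Theta(I^\vee)$ is also an insertion. Write $G_0^G(Z)$ for the Grothendieck group of equivariant coherent sheaves, and define
\[
PT^K_\beta(\Theta,q)=\sum_nq^n\,\pi_*\bigl(\cO^\virt_{P_n}\otimes\Theta(\bI)\bigr)\quad\text{in }G_0^G(Z)((q)).
\]
\end{dfn}

Sections are always available after base change to the fibre power $X^m$. Pushing forward from $X^m$ then gives the usual descendents, such as products of classes $R\rho_*(\bF\otimes\xi)$. The determinant plays the part of the square root of the virtual canonical bundle in \cite{NeOk}.

For a representation $V$ of $G$, put $\Lambda(V,t)=\sum_j(-t)^j[\Lambda^jV]$. Our first main result is the following.

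\begin{thm}\label{thmK}
For every curve class $\beta$ and insertion $\Theta$ there are finite-dimensional representations $V_1,\ldots,V_{m(\beta)}$ of $G$ such that
\begin{equation}\label{eqK}
\Delta(q)\,PT^K_\beta(\Theta,q)=\Delta(q)\,q^{d_\beta}PT^K_\beta(\Theta^\dagger,q^{-1}),\qquad
\Delta(q)=\prod_{k=1}^{m(\beta)}\Lambda\bigl(V_k,(-q)^k\bigr),
\end{equation}
and both sides lie in $G_0^G(Z)[q,q^{-1}]$. Thus $PT^K_\beta(\Theta,q)$ is a rational function with denominator $\Delta(q)$, whose expansion at $q=\infty$ is $q^{d_\beta}PT^K_\beta(\Theta^\dagger,q^{-1})$.
\end{thm}

The coefficients are integral, and the equivariant parameters are neither localized nor truncated; compare \cite[Th.~1.5(b)]{AnJo}. One can restrict \eqref{eqK} to the cycles contained in an invariant open subset of $X$. By equivariant compactification, the theorem therefore applies to smooth quasi-projective 3-folds too. Riemann--Roch gives the next statement.

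\begin{cor}\label{cor}
Let $k_1,\ldots,k_m\ge0$, and let $\bF_i$ be the pullback of $\bF$ to $P_n\times_BX^m$ using the $i$th factor. Then
\[
\sum_nq^n\,\pi_*\Bigl(\prod_i\ch_{2+k_i}(\bF_i)\cap[P_n\times_BX^m]_\virt\Bigr)\in A_*(Z\times_BX^m)_\Q((q))
\]
is a rational function with denominator a power of $\prod_{k\le m(\beta)}(1-(-q)^k)$, and satisfies the equation in Conjecture \ref{conj}(c). In particular, Conjecture \ref{conj}(a)--(f) holds for all $X,\beta,G$.
\end{cor}

This restriction on the poles implies the one proposed for disconnected series in \cite[Rem.~1.2]{Schi}. We do not determine the $V_k$. Nor do we treat relative invariants, or series valued in the homology of the stack of all complexes as in \cite[Th.~1.5]{AnJo}.

Theorem \ref{thmK} comes from a statement about cohomology groups, which is our second main result. Let $P_n^+$ be the derived enhancement of $P_n$, and $P_n^-\cong P^+_{d_\beta-n}$ the moduli space of derived duals of stable pairs. Write $\omega$ for the dualizing complex. A class in $H^i$ of $P_n^\pm$ has \emph{bidegree} $(n,i)$.

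\begin{thm}\label{thmfg}
Every closed point of $Z$ has an affine \'etale neighbourhood $U$ with the following property. There are a polynomial ring $A$ surjecting onto $\cO(U)$, and a graded complex $\mathsf N$ of modules over $A[e_1,\ldots,e_l,f_1,\ldots,f_l]$, such that $H^*(\mathsf N)$ is finitely generated and
\[
\bigoplus_n\RG(P_n^+|_U,\omega\otimes\Theta^\vee)\cong\RG_{(e)}\mathsf N,\qquad
\bigoplus_n\RG(P_n^-|_U,\omega\otimes\Theta^\vee)\cong\RG_{(f)}\mathsf N.
\]
Here $e_j,f_j$ are even variables of bidegrees $(-k_j,k_j)$, $(k_j,k_j)$ with $1\le k_j\le m(\beta)$, and $\RG_{(e)},\RG_{(f)}$ denote local cohomology along the ideals they generate.
\end{thm}

The proofs run as follows.
\begin{itemize}
\item[(i)] Both $P^+$ and $P^-$ are open in a self-dual stack $\M$. This stack need not be quasi-smooth, because of the groups $\Ext^3(F,F)$ which force the positivity hypotheses in \cite{AnJo,KaMo}. We use its dualizing complex, whose cohomology may be infinite-dimensional.
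\item[(ii)] Modifying complexes at points of a smooth divisor defines operators on this cohomology. They exist because the corresponding stacks on the divisor are quasi-smooth.
\item[(iii)] The Koszul complex of enough operators is acyclic on the cohomology supported in $\M\setminus P^\pm$. The reason is that each stratum contributes a polynomial functor of bounded degree. This proves Theorem \ref{thmfg}.
\item[(iv)] The modules $H^*(\mathsf N)$ glue over $Z$, and the Hilbert--Serre argument gives Theorem \ref{thmK}.
\end{itemize}

Comparing stable pairs with their duals is the strategy of \cite{Brid,Toda1,KaMo}. The analysis of local cohomology by weights follows Teleman \cite{Tele} and Halpern-Leistner \cite{HaLe}. Hecke operators were used in curve counting by Rennemo \cite{Renn} and Toda \cite{Toda2}, and ours are modelled on the monopole operators of \cite{BFN}. The shape of Theorem \ref{thmfg} was suggested by \cite{NeOk}, where $q$ scales two extra directions with opposite weights.

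\section{Background material}\label{s2}

Stacks are derived and locally of finite presentation over $\C$. Functors and fibre products are derived, and diagrams commute in the $\infty$-categorical sense. \emph{Amplitude} means cohomological Tor-amplitude. A stack or morphism is \emph{quasi-smooth} if its tangent complex has amplitude $\le1$. For families of complexes on $X$ or on a divisor, $\RHom$ is relative to the parameter space. Determinant lines carry their usual parity.

\subsection{Dualizing complexes}

We use ind-coherent sheaves as in \cite{GaRo}. For locally bounded below complexes they agree with quasi-coherent sheaves. Every stack $Y$ has a dualizing complex $\omega_Y$, which is locally bounded below with coherent cohomology, and is preserved by $!$-pullback. Direct image along quasi-compact representable morphisms commutes with $!$-pullback in every Cartesian square. For $h$ proper there is a counit $h_*h^!\to\mathrm{id}$.

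For $W\subset Y$ locally closed, $\RG_W$ denotes cohomology with supports in $W$, computed in an open substack in which $W$ is closed. It is the limit of the same complexes over quasi-compact open substacks.

Let $\iota:\cS\to Y$ be a closed immersion, with normal complex $\cN=\bT_{\cS/Y}[1]$. By \cite[Vol.~II, Ch.~9, \S5]{GaRo}, the local cohomology sheaf of $\omega_Y$ along $\cS$ has an exhaustive increasing filtration with graded pieces
\begin{equation}\label{filt}
\iota_*(\omega_\cS\otimes\Sym^a\cN),\qquad a\ge0,
\end{equation}
which is functorial in the formal neighbourhood of $\cS$. Quasi-smoothness is not needed here. As $\cN$ has amplitude $\ge0$, the pieces are uniformly bounded below on a quasi-compact open substack, so cohomology there commutes with the colimit.

\begin{lem}\label{lemdet}
If $g:Y\to Y'$ is quasi-smooth, then $g^!=g^*(-)\otimes\omega_g$ with $\omega_g\cong\det(\bL_g)[\rank\bL_g]$.
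\end{lem}

\begin{proof}
It is standard that $\omega_g$ is invertible and compatible with composition and base change \cite{ArGa,GaRo}. Deformation to the normal bundle \cite{Khan} gives a $\bG_m$-equivariant family over $\bA^1$ of quasi-smooth morphisms out of $Y$. It is $g$ at $1$, and the zero section of $\bT_g[1]$ at $0$. An equivariant line bundle on $Y\times\bA^1$ is pulled back from $Y$, so it suffices to treat zero sections of perfect complexes of amplitude $\le0$.

Their dualizing complexes are multiplicative in filtrations, by composition and base change. They therefore define a morphism from the K-theory sheaf to the sheaf of graded lines. The K-theory sheaf is the group completion of the sheaf of vector bundles (compare the appendix on canonical complexes in \cite{HaLe}), and for vector bundles the formula is the usual one.
\end{proof}

The next lemma is a form of a result in \cite[\S7.2]{ArGa}.

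\begin{lem}\label{lembc}
Let $u:Y_1\to Y$ and $h:Y_2\to Y$ be morphisms of quasi-smooth stacks, with $u$ proper and representable, and let $u',h'$ be their base changes. The natural map $u'^*h^!\omega_Y\to h'^!u^*\omega_Y$ is an isomorphism wherever $Y_1\times_YY_2$ is quasi-smooth.
\end{lem}

\begin{proof}
Such base change maps are compatible with composing squares, and are isomorphisms when either morphism is quasi-smooth. Working locally and factoring off smooth morphisms, we may assume that $u,h$ are closed immersions of affine schemes. Near a point $y$, write $Y$ as the derived zero locus $V(a,b)$ of two tuples of functions on a smooth scheme, whose differentials vanish at $y$. They give a basis of $H^{-1}(\bL_Y|_y)$. Choose them so that $a$ spans the kernel of the map to $H^{-1}(\bL_{Y_1}|_y)$.

Then $Y_1\to V(b)$ is quasi-smooth, so $Y_1=V(b,c)$ for a further tuple $c$. The morphism $u$ is given by equations $a=\alpha b+\gamma c$, with $\alpha(y)=\gamma(y)=0$. After replacing $a$ by $a-\alpha b$, it is the base change of $V(c)\to V(a)$ along the quasi-smooth morphism $p:Y\to V(a)$.

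Quasi-smoothness of $Y_1\times_YY_2$ at $y$ says that the span of $a$ injects into $H^{-1}(\bL_{Y_2}|_y)$. So $p\circ h$ is quasi-smooth too. The base change maps for $p$ and $p\circ h$ are isomorphisms, hence so is that for $h$ on $p^!\omega_{V(a)}=\omega_Y$.
\end{proof}

\subsection{Cubes and Koszul complexes}\label{s22}

A cube of complexes is \emph{Cartesian} if its total fibre is zero, and \emph{strongly Cartesian} if all its 2-dimensional faces are Cartesian. We need three facts \cite{Good}.
\begin{itemize}
\item[(C1)] A cube is Cartesian if all its faces in some fixed set of directions are.
\item[(C2)] If every edge of an $l$-cube is subdivided in two, and the resulting $2^l$ cubes are Cartesian, then so is the original cube.
\item[(C3)] $\Sym^a$ takes strongly Cartesian cubes of dimension $>a$ to Cartesian cubes.
\end{itemize}
The last holds because $\Sym^a$ is a summand of the diagonal of a functor which is exact in each of $a$ variables.

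Commuting operators $e_1,\ldots,e_l$ on a complex $M$ define a cube. Its total cofibre is the Koszul complex, written $M/(e)$. If $M/(e)=0$, then $M/(e_1^r,\ldots,e_l^r)=0$ for all $r$, and $\RG_{(e)}M=0$.

\subsection{A self-dual moduli stack}\label{s23}

Consider perfect complexes $I$ on the fibres of $\rho$, with trivialized determinant, which have amplitude $[-1,1]$ and are line bundles in degree $0$ outside a closed subset of dimension $\le1$. These are open conditions in the stack of perfect complexes with trivialized determinant \cite{ToVa,STV}.

By depth, the local cohomology of $I$ along a subset of codimension $c$ vanishes in degrees $<c-1$. It follows that $H^{-1}(I)=0$ and that $H^0(I)$ is torsion-free, hence an ideal sheaf. Let $z(I)$ be the sum of the 1-cycles of $\cO/H^0(I)$ and $H^1(I)$, and put $n(I)=\chi(\cO)-\chi(I)$. The case $c=3$ shows that $I$ is a line bundle exactly outside the support of $z(I)$. We shall see in \S\ref{s24} that $z$ is a morphism on the reduced stack.

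Let $\M=\coprod_n\M_n$ be the part where $z(I)\in Z$. The involution $I\mapsto I^\vee$ preserves $\M$ and $z$, and sends $n$ to $d_\beta-n$. An \'etale map $U\to Z$ determines an \'etale map $\M_U\to\M$.

If $H^1(I)$ has finite length, the inclusion $H^0(I)\to\cO$ extends to $I\to\cO$, and the cone is a pure sheaf by the depth estimate. So $I$ is a stable pair. The open substack of such $I$ in $\M_n$ is $P_n^+$. It is quasi-smooth with truncation $P_n$, and induces the usual obstruction theory \cite{PaTh1,STV}. Duality carries $P^+=\coprod P_n^+$ to an open substack $P^-=\coprod P_n^-$.

\begin{prop}\label{strata}
Every geometric point $I$ of $\M$ lies in a unique triangle
\begin{equation}\label{tri}
F[-1]\longrightarrow I\longrightarrow I',
\end{equation}
with $F$ a pure 1-dimensional sheaf and $I'$ the dual of a stable pair. We have $F=0$ exactly on $P^-$, and $\Hom(F',F)=\Hom(F'[-1],I)$ for all pure 1-dimensional $F'$. Put $r(I)=n(I')$.

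\noindent{\bf(a)} Under specialization, the limit of the cycle of $F$ is at most the cycle of the special $F$. Where $\deg F$ is fixed, the sets $\{r\le c\}$ are closed. The function $r$ is bounded above.

\noindent{\bf(b)} Let $\cS$ be the stack of triangles \eqref{tri} with fixed $n$, $\deg F$ and $r$. Then $\cS\to\M$ is a locally closed immersion with normal complex $\RHom(F,I')[2]$.

\noindent{\bf(c)} Let $\cZ$ be the corresponding stack of pairs $(F,I')$, with the determinant of $F[-1]\oplus I'$ trivialized. Then $g:\cS\to\cZ$ is the total space of $\RHom(I',F)$, which has amplitude $[-1,1]$ and rank $\chi(F)$. In particular $g$ is quasi-smooth.
\end{prop}

\begin{proof}
Let $F^\dagger$ be the quotient of $H^1(I^\vee)$ by its maximal subsheaf of finite length. The fibre of $I^\vee\to F^\dagger[-1]$ has amplitude $[-1,1]$, and its $H^1$ has finite length, so it is a stable pair. Dualizing gives \eqref{tri}. A stable pair has no nonzero map to $F'[-j]$ for $j\ge1$ and $F'$ pure. The dual of this gives the universal property and uniqueness.

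The top cohomology sheaf $H^1(I^\vee)$ commutes with base change. So a flat limit of $F^\dagger$ is a quotient of the special $H^1(I^\vee)$. If it has the same degree as the special $F^\dagger$, it surjects onto it. With generic flatness this proves the first two claims of (a). The third holds because $\chi$ is bounded below on stable pairs of bounded degree.

For (b), remove the closed set where $\deg F$ is larger than prescribed, or is equal with $r$ smaller. Over what remains, the truncation of $\cS$ is open and closed in a relative Quot scheme of $H^1(I^\vee)$, so it is proper. Each nonempty fibre is the single quotient $F^\dagger$. Its tangent space is zero, since a finite length sheaf has no nonzero map to a pure one. Hence we have a closed immersion. The formulae for the normal complex and for $g$ are the usual ones for extensions. Finally $I'^\vee\otimes F$ has cohomology in degrees $-1,0,1$, the last of finite length. This gives the amplitude in (c), and Riemann--Roch gives the rank.
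\end{proof}

Scaling $F$ defines a weight decomposition of complexes on $\cZ$. Here $\omega_\cZ$ has weight $0$, the normal complex has weight $-1$, and complexes of nonzero weight have no global cohomology. Since $g_*\cO_\cS=\Sym\RHom(I',F)^\vee$, a perfect complex $C$ of weight $b$ satisfies
\begin{equation}\label{wt}
\RG\bigl(\cS,g^*(\omega_\cZ\otimes C)\bigr)=\RG\bigl(\cZ,\omega_\cZ\otimes C\otimes\Sym^b\RHom(I',F)^\vee\bigr).
\end{equation}
This is zero for $b<0$. The same holds over any open substack of $\cZ$.

\begin{lem}\label{lemw}
There is $w\ge0$ such that, on every stratum $\cS$, the complex $\omega_\cS\otimes\Theta^\vee$ has a finite filtration by complexes $g^*(\omega_\cZ\otimes C)$, with $C$ perfect of pure weight $\le w$.
\end{lem}

\begin{proof}
The triangle \eqref{tri} filters $E^\vee$ by pullbacks of bounded weight. By Lemma \ref{lemdet}, $\omega_g$ has weight $-\chi(F)$, while $\det R\rho_*(I\otimes L)^{-1}$ has weight $\chi(F\otimes L)$. The sum is the degree of $L$ on the cycle of $F$, which is bounded.
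\end{proof}

We fix one $w$ which works for both $\Theta$ and $\Theta^\dagger$.

\subsection{Functions on the Chow variety}\label{s24}

The cycle map is defined only on the reduced stack, so cohomology sheaves on $Z$ are not obviously $\cO_Z$-modules. This section provides a substitute.

An \emph{admissible divisor} is a hyperplane section $S\subset X$, over an open subset of $B$, containing no curve of degree $\le D$ in a fibre. The hyperplane may vary with the point of $B$. The trace-free complex $\mathcal End(I)_0$ is supported on $z(I)$ and has cycle $-2z(I)$. So if $\phi$ is a function defined near $S\cap z(I)$, then
\[
-\tfrac12\operatorname{tr}\bigl(\phi\mid R\rho_*\mathcal End(I|_S)_0\bigr)
\]
is a function on the derived stack, whose value is the sum of $\phi$ over the 0-cycle $S\cdot z(I)$.

The Chow form $\Phi_z$ of a cycle satisfies
\[
\Phi_z(h_0,h_1)/\Phi_z(h_0,h_1')=\prod_{x\in z\cdot\{h_0=0\}}(h_1/h_1')(x),
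\]
and similarly in its first argument. Its values at general pairs of linear forms span the Chow coordinates. Hence ratios of Chow coordinates are locally polynomials in the traces above. In particular $z$ is a morphism on the reduced stack.

Let $\cR$ be the \'etale sheaf on $Z$ of functions on $\M_U$ which depend only on the restrictions of $I$ to finitely many admissible divisors $S_i$, and whose values at points are those of a regular function on $U$. Precisely, we take $H^0(\cO)$ of the full image of $\M_U$ in $U_{\rm dR}\times\prod_i\Perf(S_i/B)$, the last product being over $B$. We impose the condition on values, take the colimit over the $S_i$, and sheafify. There is a homomorphism $\cR\to\cO_Z$.

A \emph{chart} is an affine \'etale $U\to Z$ with a closed embedding $U\subset\bA^s$ and lifts of the coordinates to $\cR(U)$. We always shrink $U$ so that the lifts are represented by functions as above. Charts exist near every point. A chart gives a morphism $\M_U\to\bA^s$, and hence a homomorphism from the \'etale structure sheaf of $\bA^s$ to $\cR|_U$. Call an $\cR$-module \emph{coherent} if it is a coherent $\cO_{\bA^s}$-module in every chart. Coherent $\cR$-modules form an abelian category. It contains the direct images on $Z$ of bounded coherent complexes on $P_n^\pm$, since $P_n^\pm|_U\to\bA^s$ is proper.

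Let $\cF$ be coherent and supported on a reduced closed subscheme $W$. Define
\begin{equation}\label{dev}
\cF^{(0)}\subset\cF^{(1)}\subset\cdots\subset\cF
\end{equation}
by letting $\cF^{(j)}$ consist of the sections whose germs at the generic points of $W$ are killed by the $j$th power of the maximal ideal of $\cR$. These generic stalks have finite length in a chart. Elements of the maximal ideal act nilpotently on them, as each may be adjoined to a chart as a further coordinate. So \eqref{dev} is a finite filtration by coherent submodules. The quotients $\cF^{(j+1)}/\cF^{(j)}$ are torsion-free coherent $\cO_W$-modules, and the support of $\cF^{(0)}$ is nowhere dense in $W$. Repeating the construction gives a canonical finite filtration of $\cF$ by coherent $\cO_Z$-modules.

The group $G(\C)$ acts on $(Z,\cR)$. Call an action on a coherent $\cR$-module \emph{algebraic} if there is a finite invariant filtration by $G$-equivariant coherent $\cO_Z$-modules. This property passes to invariant subquotients and to extensions. Such a module has a class in $G_0^G(Z)$, additive in exact sequences, by the Schreier refinement theorem.

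\section{Proofs of Theorems \ref{thmK} and \ref{thmfg}}\label{s3}

Write $\Omega=\omega_\M\otimes\Theta^\vee$. Cohomology of $\M$ and its substacks always means the direct sum over $n$.

\subsection{Hecke operators}\label{s31}

Let $i:S\to X$ be an admissible divisor, smooth over $B$ after shrinking $B$.

\begin{lem}\label{lemtriv}
For families $Q$ of perfect complexes on $S$, there is an isomorphism $\det(i_*Q)\cong\cO(S)^{\rank Q}$. It is additive in $Q$, and compatible with base change and with restriction to open subsets.
\end{lem}

\begin{proof}
Both sides are morphisms out of the K-theory sheaf of $S$. So it suffices to treat vector bundles, compatibly with direct sums. Vector bundles on a divisor are classified by a Weil restriction of $B\mathrm{GL}_r$, which is smooth over the stack $[\bA^1/\bG_m]$ of divisors. In this universal case the tautological isomorphism off the divisor has at most one extension. It extends locally, by the resolution $\cO(-S)^r\to\cO^r$. Uniqueness gives descent and all compatibilities.
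\end{proof}

Let $\cB$ be the stack of perfect complexes $C$ on the fibres of $S$, with trivialized determinant and amplitude $[-1,1]$, which are line bundles outside a finite set. Then $H^0(C)$ is torsion-free, $H^1(C)$ has finite length, and there is no other cohomology. Thus $\Ext^{<0}(C,C\otimes K_S)=0$, and $\cB$ is quasi-smooth by Serre duality. So is the stack $\Coh_k(S)$ of sheaves of length $k$ on the fibres.

Fix $k\ge1$. Let $\cE$ be the stack of triangles
\[
C'\longrightarrow C\longrightarrow Q[-1],\qquad C\in\cB,\quad Q\in\Coh_k(S),
\]
with $H^1(C)\to Q$ surjective. Equivalently, $C'$ has amplitude $[-1,1]$. The morphism $u:\cE\to\cB$ which remembers $C$ is proper, since its truncation is a Quot scheme.

The pairs $(C',Q)$ form a stack isomorphic to $\cB\times_B\Coh_k(S)$, by twisting $C'$ with its inverse determinant. Over it, $\cE$ is the total space of $\RHom(Q,C')[2]$, which has amplitude $[-1,1]$. So $\cE$ is quasi-smooth, although $u$ need not be. As $\bT_u=\RHom(C',Q)[-1]$, Lemma \ref{lemdet} applied to $\cE$ and $\cB$ gives
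\[
\omega_u:=\omega_\cE\otimes u^*\omega_\cB^{-1}\cong\det\RHom(C',Q)[-k].
\]
Pullback of functions now defines a morphism
\begin{equation}\label{unit}
\omega_\cB\longrightarrow u_*u^*\omega_\cB=u_*(\omega_\cE\otimes\omega_u^{-1}).
\end{equation}

\begin{lem}\label{lemloc}
Let $z\in Z$ be a closed point. There is an isomorphism
\[
\omega_u\cong\det R\rho_*(Q\otimes L)[-k]
\]
on an open substack of $\cE$ which contains all triangles with $C=I|_S$ and $z(I)$ in a neighbourhood of $z$.
\end{lem}

\begin{proof}
Shrink $B$, and choose a finite linear projection $\nu:S\to\bP^2\times B$ which is \'etale and injective on $z\cap S$ and maps it into $\bA^2$. Choose an affine open $S^\circ\subset\nu^{-1}(\bA^2)$ containing $z\cap S$, on which $L$ is trivial. Let $\Sigma$ be the finite set where $C$ is not a line bundle. It contains the support of $Q$. We work on the open substack where $\Sigma\subset S^\circ$ and $\nu$ is \'etale and injective on $\Sigma$.

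For perfect $T$ on $S$ put
\[
\langle T\rangle=\det\RHom(C',T)\otimes\det\RHom(\det C',T)^{-1}.
\]
This is additive in $T$, and trivial if the support of $T$ misses $\Sigma$. The map $\nu^*\nu_*Q\to Q$ is an isomorphism near $\Sigma$. By the Koszul resolution of the diagonal in $\bP^2\times\bA^2$, the sheaf $\nu_*Q$ has the same K-class as $R\rho_*Q\otimes\cO_y$, for a point $y\notin\bA^2$. Hence $\langle Q\rangle\cong\langle R\rho_*Q\otimes\nu^*\cO_y\rangle$ is trivial.

Since $\det C'\cong\det Q$, it remains to identify the line bundles $\det\RHom(\det Q,Q)$ and $\det R\rho_*Q$ on $\Coh_k(S^\circ)$. They agree on the truncation, where $\det Q$ is trivial because $Q$ has codimension 2. The isomorphism lifts, because $\Coh_k(S^\circ)$ is the quotient of a derived affine scheme by $\mathrm{GL}_k$.
\end{proof}

\begin{dfn}
A \emph{Hecke datum} over an \'etale $U\to Z$ consists of $S$ and $k$ as above, choices as in the proof of Lemma \ref{lemloc} valid over $U$, and a \emph{cluster} $\sigma$. This is an open and closed subset of the finite $U$-scheme $\{(z,x):x\in z\cap S\}$, disjoint from the sections $x_i$.

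Let $\cH\subset\M_U\times_\cB\cE$ be the open and closed part where $Q$ is supported in $\sigma$. By adjunction it carries a triangle
\[
I_-\longrightarrow I_+\longrightarrow i_*Q[-1],
\]
where $I_+$ is the point of $\M_U$. Lemma \ref{lemtriv} trivializes $\det I_-$, so $I_-$ is a point of $\M_U$ with the same cycle, and $n(I_-)=n(I_+)-k$. Let $u,v:\cH\to\M_U$ classify $I_+,I_-$. Both are proper, since duality turns $v$ into a morphism of the same kind as $u$.

We have $E(I_-)=E(I_+)$, so Lemma \ref{lemloc} gives $\omega_u^{-1}\otimes\Theta(I_+)^\vee\cong\Theta(I_-)^\vee[k]$. The $!$-pullback of \eqref{unit}, followed by the counit for $v$, defines the \emph{lowering operator}
\[
e:\RG(\M_U,\Omega)\longrightarrow\RG\bigl(\cH,\omega_\cH\otimes\Theta(I_-)^\vee\bigr)[k]\longrightarrow\RG(\M_U,\Omega)[k].
\]
It has bidegree $(-k,k)$. It is even, because the parity of the determinant line also changes by $k$. Conjugating a lowering operator for $\Theta^\dagger$ by duality gives a \emph{raising operator} $f$, of bidegree $(k,k)$. We speak of lowering and raising data accordingly.
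\end{dfn}

Call two admissible divisors \emph{disjoint over $U$} if their intersection meets no cycle of $U$. We use the same word for data, and for sections of $\cR$, by reference to their divisors. A \emph{system} is a finite set of pairwise disjoint data.

The operators of a system commute, as follows. For a subset $J$ of the system, let $\cH_J$ be the fibre product over $\M_U$ of the $u_j$, $j\in J$. It carries the original complex $I_+$, and the complex $I_-$ obtained by making all the modifications. For $j\in J$ there are proper morphisms $u_j,v_j:\cH_J\to\cH_{J\setminus j}$, which keep $I_+$ and $I_-$ respectively.

The $j$th modification changes neither the complex nor its determinant outside $\sigma_j$. Hence squares formed by morphisms with different indices are Cartesian, and $u_j,v_j$ commute with the maps to $\cB_{j'},\cE_{j'}$ for $j'\ne j$. Put $\Omega_J=\omega_{\cH_J}\otimes\Theta(I_-)^\vee[\sum_{j\in J}k_j]$. We have morphisms of sheaves
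\begin{equation}\label{grid}
\Omega_{J\setminus j}\longrightarrow u_{j*}\Omega_J,\qquad v_{j*}\Omega_J\longrightarrow\Omega_{J\setminus j}[k_j].
\end{equation}
Those of the first kind are $!$-pulled back from the exterior product of the arrows \eqref{unit} on $\prod_j\cB_j$. Those of the second kind are counits, which are natural transformations compatible with base change. The twists by $\Theta$ are compatible by additivity of the determinant. So the morphisms \eqref{grid} with different indices commute coherently.

Taking cohomology gives a cube with every edge subdivided into a $u$-step and a $v$-step, and with equal opposite faces. This is an action of the free commutative monoid on the operators. It is compatible with shrinking $U$, with deleting data, and with sections of $\cR$ disjoint from the system. Modifications do not change $I$ at the generic points of $z(I)$. So the operators also act on the cohomology of $P^\pm$, and on cohomology with supports in their complements.

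\subsection{Acyclicity away from the stable pair spaces}

Call a system \emph{complete} if the following holds. For every cycle $z$ of $U$ and every subcycle $0<z'\le z$, there are at least $2w+1$ lowering data, and at least $2w+1$ raising data, for which the part of $z'\cdot S_j$ in $\sigma_j$ has degree $k_j$.

\begin{lem}\label{exist}
Every closed point $z\in Z$ has an \'etale neighbourhood with a complete system in which all $k_j\le m(\beta)$. It can be chosen disjoint from any given finite set of admissible divisors.
\end{lem}

\begin{proof}
Write $z=\sum m_\Gamma\Gamma$. For each component $\Gamma$, each $1\le k\le m_\Gamma$ and each of the two types, take $2w+1$ general hyperplane sections. On each choose one point of $\Gamma$. These points extend to clusters on an \'etale neighbourhood. If $z'\le z$ has multiplicity $k>0$ along $\Gamma$, the data labelled $(\Gamma,k)$ satisfy the condition.

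Subcycles of cycles of $U$ form a finite $U$-scheme, on which the degrees in question are locally constant. So the condition holds after shrinking $U$.
\end{proof}

\begin{prop}\label{key}
For a complete system, the Koszul complex of the lowering operators on $\RG_{\M_U\setminus P^-}(\Omega)$ is acyclic. So is that of the raising operators on $\RG_{\M_U\setminus P^+}(\Omega)$.
\end{prop}

\begin{proof}
By duality it suffices to prove the first statement.

\smallskip\noindent\emph{Step 1: reduction to one stratum.}
Partition $\M_U\setminus P^-$ according to the degree of $F$ in \eqref{tri} and the lengths of $F|_{S_j}$ along the $\sigma_j$. By Proposition \ref{strata}(a) this is a finite stratification, and it is preserved by modifications. So it suffices to treat one piece $Y$. By completeness and (C1), we may keep only $2w+1$ lowering data, for each of which $F|_{S_j}$ has length $k_j$ along $\sigma_j$.

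At a point of $\cH_J$ over $Y$, let $F_\pm$ and $r_\pm$ be the invariants of $I_\pm$. The universal property of $F$ gives $F_-=\ker(F_+\to\bigoplus_{j\in J}Q_j)$. Therefore $r_-\le r_+$, with equality exactly when each $Q_j$ is identified with the summand of $F_+|_{S_j}$ along $\sigma_j$.

The closed subsets $\{r_+\le c\}$ and $\{r_+\le c,\ r_-<c\}$ are preserved by taking preimages under $u_j$ and images under $v_j$. So they may be used as supports in \eqref{grid}. In particular the operators preserve the filtration of $\RG_Y(\Omega)$ by the supports $\{r\le c\}$. As $r$ is bounded above, $\RG_Y(\Omega)$ is a limit of quotients with finitely many graded pieces.

It therefore suffices to prove that the cube of operators on one graded piece is Cartesian. This cube is subdivided, with vertices
\[
\RG_{\Sigma_J}(\Omega_J),\qquad\Sigma_J=\{r_+=r_-=c\}\subset\cH_J.
\]
Each small cube has either $w+1$ directions which are $v$-steps, or $w+1$ which are $u$-steps. By (C1) and (C2), we need only treat $(w+1)$-cubes consisting of steps of one kind.

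\smallskip\noindent\emph{Step 2: the geometry of $\Sigma_J$.}
Pull back to $\cH_J$ the stratum $\cS$ containing $I_+$. Let $\cS_J$ be the open part with underlying set $\Sigma_J$. Its normal complex $\cN_J=\RHom(F_+,I')[2]$ has weight $-1$.

On $\cS_J$ the sheaves $Q_j$ are determined by $F_+$. Extending $F_+[-1]\to\bigoplus Q_j[-1]$ to $I_+$ amounts to lifting the extension class $I'\to F_+$ to $F_-$. So $\cS_J$ is the total space of $\RHom(I',F_-)$ over the stack $\cZ$ of pairs $(F_+,I')$. The morphisms $u_j:\cS_J\to\cS_{J\setminus j}$ are the linear maps induced by the inclusions among the sheaves $F_-$.

On the other hand, $F_+$ is recovered from $F_-$ by twisting with $\cO(S_j)$ along the $\sigma_j$. Hence the morphisms $v_j:\cS_J\to\cS_{J\setminus j}$ are isomorphisms. In Steps 3 and 4 we work over a quasi-compact open part of $\cZ$, and pass to the limit afterwards.

\smallskip\noindent\emph{Step 3: cubes of $v$-steps.}
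Here we have a cube of formal neighbourhoods of a single stack $\cS$, and $I_-$ is the same at every vertex. By \eqref{filt}, the cube of cohomologies is filtered by the cubes
\[
J\longmapsto\RG\bigl(\cS,\omega_\cS\otimes\Theta(I_-)^\vee\otimes\Sym^a\cN_J\bigr).
\]
For $a>w$ every vertex is zero, by Lemma \ref{lemw} and \eqref{wt}. The squares formed by the $v_j$ are Cartesian, so $J\mapsto\cN_J$ is strongly Cartesian. For $a\le w$ the cube is therefore Cartesian by (C3).

\smallskip\noindent\emph{Step 4: cubes of $u$-steps.}
Let $J_0$ be the initial vertex. The cube is obtained by tensoring the local cohomology sheaf of $\Omega_{J_0}$ along $\cS_{J_0}$ with the pullbacks of the arrows \eqref{unit}, using the $!$-tensor product, and then restricting to the open parts $\Sigma_J$. This is functorial in that sheaf. By \eqref{filt} and Lemma \ref{lemw}, we may replace the sheaf by the direct image of $g^*(\omega_\cZ\otimes C)$ from $\cS_{J_0}$, where $C$ is perfect of weight $b\le w$. By base change we obtain a cube of sheaves on the stacks $\cS_J$. Its edges are twists of the maps adjoint to
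\begin{equation}\label{lead}
u_j^*\omega_{\cS_{J\setminus j}}\longrightarrow\omega_{\cS_J}\otimes\omega_{u_j}^{-1}.
\end{equation}

We claim that \eqref{lead} is an isomorphism. Each side is the pullback of $\omega_\cZ$ along a quasi-smooth morphism, twisted by an invertible complex. Such pullbacks commute with $!$-restriction to the fibres over closed points of $\cZ$. These restrictions detect isomorphisms of bounded below complexes with coherent cohomology. The fibres of $\cS_{J\setminus j}$ and $\cS_J$ are quasi-smooth by Proposition \ref{strata}(c), and the latter is open in the base change of the former along $\cE_j\to\cB_j$. So the claim follows from Lemma \ref{lembc}.

Thus our cube of sheaves is the cube of ordinary pullbacks of $g^*(\omega_\cZ\otimes C)$. By \eqref{wt} its cohomology is
\[
J\longmapsto\RG\bigl(\cZ,\omega_\cZ\otimes C\otimes\Sym^b\RHom(I',F_-)^\vee\bigr),\qquad
F_-=\ker\Bigl(F_+\to\bigoplus_{j\in J}Q_j\Bigr).
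\]
The cube $J\mapsto F_-$ is strongly Cartesian and $b\le w$, so (C3) applies again.
\end{proof}

\subsection{Proof of Theorem \ref{thmfg}}\label{s33}

Choose a chart $U\subset\operatorname{Spec}A$, and a complete system disjoint from it as in Lemma \ref{exist}. Put $M=\RG(\M_U,\Omega)$ and $M^\pm=\RG(P^\pm|_U,\Omega)$. By Proposition \ref{key}, restriction gives isomorphisms
\[
M^+/(e,f)\cong M/(e,f)\cong M^-/(e,f).
\]
The left side vanishes for $n\ll0$, and the right side for $n\gg0$. For each $n$ their total cohomology is finite over $A$, as $P_n^\pm|_U$ is quasi-smooth and proper over $A$. So the total cohomology of $M/(e,f)$ is a finite $A$-module.

Taking limits for each $n$ separately, define
\[
\mathsf N=\varprojlim_rM/(e^r,f^r)\cong\varprojlim_rM^\pm/(e^r,f^r).
\]
The $r$th term is built from copies of $M/(e,f)$, shifted by the bidegrees of monomials. All the operators have positive cohomological degree, so the limit stabilizes in each cohomological degree. Hence $\mathsf N$ is bounded below, each $H^i(\mathsf N)$ is finite over $A$, and $\mathsf N/(e,f)=M/(e,f)$.

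For any operator $t$ on a complex $T$, the module $H^*(T)/tH^*(T)$ embeds in the cohomology of the cone of $t$. Remove the operators from $\mathsf N/(e,f)$ one at a time, and apply Nakayama's lemma for the cohomological grading. This shows that $H^*(\mathsf N)$ is finitely generated over $A[e,f]$.

Since $M^+$ vanishes for $n\ll0$, it is $(f)$-complete and $(e)$-torsion. So $\mathsf N$ is its $(e)$-completion, and $\RG_{(e)}\mathsf N=\RG_{(e)}M^+=M^+$. Symmetrically $\RG_{(f)}\mathsf N=M^-$.\qed

\subsection{Gluing over the Chow variety}

\begin{prop}\label{glue}
{\bf(a)} The modules $H^*(\mathsf N)$ define a bigraded \'etale sheaf $\cK$ on $Z$, independent of all choices. Its components are coherent $\cR$-modules with algebraic $G$-action.

\noindent{\bf(b)} All Hecke operators act on $\cK$. They are $\cR$-linear and commute with each other, whether or not they are disjoint.

\noindent{\bf(c)} The sheaves $H^a_+(\cK)=H^a_{(e)}(\cK)$ and $H^a_-(\cK)=H^a_{(f)}(\cK)$ do not depend on the complete system. They are the $E_2$-terms of finite, $G(\C)$-equivariant spectral sequences of $\cR$-modules converging to $R^*\pi_*(\Omega|_{P^\pm})$.
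\end{prop}

\begin{proof}
The construction of $H^*(\mathsf N)$ commutes with \'etale base change, because that of $M^\pm$ does and the limit stabilizes.

Suppose we enlarge a complete system. Then $\mathsf N$ does not change, as it is bounded below and the new operators have positive degree. The module $H^*(\mathsf N)/(e)$ is finite over $A[f]$, so $i-n$ is bounded on it. A new lowering operator increases $i-n$, so it acts nilpotently on this quotient. Thus the support defined by the lowering operators does not change, and the spectral sequences of the \v Cech complexes for $\RG_{(e)}\mathsf N$ agree from $E_2$ onwards. The same holds for raising operators.

Locally, any finite collection of systems has a complete system disjoint from all of them, by Lemma \ref{exist}. Compare two complete systems through their unions with such a third. Using a fourth, we see that the comparison does not depend on the third. It follows that it satisfies the cocycle condition. This constructs $\cK$ and the spectral sequences canonically, so they are $G(\C)$-equivariant. A given Hecke operator, or finitely many sections of $\cR$, act by using a complete system disjoint from them. In particular the components of $\cK$ are coherent in every chart.

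Now let $T$ be a smooth variety with trivial canonical bundle, and apply the construction to $X\times T\to B\times T$. A constant system and a product chart show that the resulting sheaf is $\cK\boxtimes\cO_T$, up to a shift. A Hecke operator for this family specializes at $t\in T$ to the operator of the specialized datum. Indeed \eqref{unit} and the counit commute with the quasi-smooth base change $B\times\{t\}\to B\times T$.

For (b), let $e$ be a Hecke operator of either type, with hyperplane $\{h=0\}$. Let $\phi$ be another Hecke operator or a section of $\cR$. Take $T$ to be the space of linear forms, and deform the hyperplane to $\{h+t=0\}$. \'Etale locally near $Z\times\{0\}$ the datum extends. The cluster, the projection $\nu$ and the trivialization of $L$ clearly do, and the last isomorphism in Lemma \ref{lemloc} extends by the affineness used there. Choose a product chart disjoint from the operators concerned. The commutator of the extended operator with $\phi$ vanishes on the open set where they are disjoint. This set is dense in every fibre over $Z$, so it contains all associated points of the components of $\cK\boxtimes\cO_T$. Thus the commutator is zero, and we specialize to $t=0$.

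Finally take $T=G$. The automorphism $(x,\gamma)\mapsto(\gamma x,\gamma)$ of $X\times G$ acts on $\cK\boxtimes\cO_G$, and specializes at each $\gamma$ to the action of $\gamma$ on $\cK$. A section of a sheaf $\cF\boxtimes\cO_G$ vanishes if it vanishes on all these slices. So the automorphism preserves the pullback of the canonical filtration of \S\ref{s24}, and makes each graded piece a $G$-equivariant coherent sheaf. The action is therefore algebraic.
\end{proof}

\subsection{Proof of Theorem \ref{thmK}}

Apply \eqref{dev} to all components of $\cK$ at once, with $W$ the support of $\cK$. The resulting submodules are preserved by $G$ and by the Hecke operators. By Theorem \ref{thmfg}, $W$ is closed, the filtration is finite, and its terms are locally finitely generated over the operators. By Noetherian induction, $\cK$ has a finite invariant filtration with the following graded pieces $\cF$. Each is a bigraded sum of torsion-free coherent sheaves on a reduced closed $W\subset Z$, and is \'etale locally finite over $\cO_W[e,f]$, with all $k_j\le m(\beta)$. Each is $G$-equivariant by the last paragraph of the preceding proof.

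Fix such an $\cF$. Consider the sheaf of homogeneous $\cO_W$-linear endomorphisms of $\cF$ which commute with all Hecke operators. Locally it is the subsheaf of $\mathcal End_{\cO_W[e,f]}(\cF)$ cut out by linear conditions at the generic points, so it is coherent in each bidegree. So is its centre, for the same reason. By Proposition \ref{glue}(b), the centre contains all Hecke operators. Let $\cV_k^\pm$ be its part of bidegree $(\pm k,k)$. These are $G$-equivariant coherent sheaves defined on all of $W$.

Choose an equivariant ample line bundle $\cO(1)$ on $Z$, an integer $c\gg0$, and equivariant surjections $T_k^\pm\otimes\cO_W(-c)\to\cV_k^\pm$ with $T_k^\pm$ finite-dimensional representations. Then $\cF$ is a finite equivariant module over
\[
\mathcal A=\Sym_{\cO_W}\Bigl(\bigoplus_{k\le m(\beta)}(T_k^+\oplus T_k^-)\otimes\cO_W(-c)\Bigr).
\]
By the bidegree argument in Proposition \ref{glue}, $H^a_\pm(\cF)$ is local cohomology along the ideal generated by the $T_k^\mp$. Put
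\[
\chi_\pm(\cF)=\sum_{a,i,n}(-1)^{a+i}q^n\bigl[H^a_\pm(\cF)_{(n,i)}\bigr].
\]
For each $n$ this is a finite sum of classes of coherent sheaves, and it vanishes for $\pm n\ll0$. To see this, locally take a finite free resolution over $A[e,f]$. The local cohomology of $A[e,f]$ along $(e)$ has as basis the monomials $e^{-\alpha}f^\gamma$ with all $\alpha_j>0$ and $\gamma_j\ge0$. Only finitely many have a given $n$, and none has $n<0$. The case of $(f)$ is symmetric.

The Koszul complex of $\cF$ on all the generators of $\mathcal A$ has coherent total homology, killed by those generators. So applying either local cohomology functor leaves it unchanged. Taking Euler characteristics gives
\[
\Delta_\cF(q)\,\chi_+(\cF)=\sum_{j,i,n}(-1)^{j+i}q^n\bigl[\mathcal Tor_j^{\mathcal A}(\cF,\cO_W)_{(n,i)}\bigr]=\Delta_\cF(q)\,\chi_-(\cF),
\]
where the middle term is a Laurent polynomial and
\[
\Delta_\cF(q)=\prod_{k\le m(\beta)}\Lambda\bigl(T_k^+\otimes\cO(-c),(-q)^k\bigr)\,\Lambda\bigl(T_k^-\otimes\cO(-c),(-q)^{-k}\bigr).
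\]
Now $\cO(-c)$ is a subbundle of $V\otimes\cO$ for some representation $V$. Also, for any representation $V'$, the polynomial $\Lambda(V',t^{-1})$ is a unit times $\Lambda(V'^*,t)$. Hence $\Delta_\cF$ divides a product $\Delta$ of the form in \eqref{eqK}. Choose one $\Delta$ which works for all the finitely many pieces $\cF$.

By the long exact sequences of local cohomology and Proposition \ref{glue}(c),
\[
\sum_\cF\chi_\pm(\cF)=\sum_nq^n\,\pi_*\bigl[\omega_{P_n^\pm}\otimes\Theta^\vee\bigr].
\]
So these two series become the same Laurent polynomial when multiplied by $\Delta$. Apply Grothendieck duality on $Z$. It replaces each $V_k$ by its dual, and $\pi_*[\omega\otimes\Theta^\vee]$ by $\pi_*(\cO^\virt\otimes\Theta)$. The series for $P^+$ becomes $PT^K_\beta(\Theta,q)$. Since $I\mapsto I^\vee$ identifies $P_n^-$ with $P^+_{d_\beta-n}$, the series for $P^-$ becomes $q^{d_\beta}PT^K_\beta(\Theta^\dagger,q^{-1})$. This proves \eqref{eqK}.\qed

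\subsection{Proof of Corollary \ref{cor}}

Take $G$ trivial and $L=\cO_X$, and base change to $X^m$ with its tautological sections. Call a class \emph{tautological} if it is the pushforward, along some projection $X^{m+m'}\to X^m$, of a polynomial in the $\ch_j(x_i^*I)$ with coefficients in $A^*(X^{m+m'})_\Q$ independent of $n$. Tautological classes form an algebra. The virtual dimension does not depend on $n$, so only finitely many degrees matter.

Capping a class with the $[P_n^\pm]_\virt$ and pushing forward to $Z\times_BX^m$ gives two series. Call the class \emph{good} if they agree after multiplication by a power of $\prod_{k\le m(\beta)}(1-(-q)^k)$.

Virtual Riemann--Roch \cite{FaGo,Khan} sends $\cO^\virt\otimes\Theta$ to $\ch(E)\,\theta\cap[P_n^\pm]_\virt$, times the Todd class of the base, where
\[
\theta=\exp\bigl(c_1(R\rho_*I)\bigr)\td\bigl(\RHom(I,I)_0[1]\bigr).
\]
So $\ch(E)\,\theta$ is good by Theorem \ref{thmK}. The Adams operations $\psi^a(x_i^*I)$ are integer polynomials in exterior powers, and $\ch(\psi^a)=\sum_ja^j\ch_j$. Varying $a$, we see that $\alpha\theta$ is good for every monomial $\alpha$ in the $\ch_j(x_i^*I)$, and hence for every tautological $\alpha$. By Grothendieck--Riemann--Roch, $\theta$ is tautological with constant term $1$, so $\theta^{-1}$ is tautological. Therefore every tautological class is good.

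On $P^+$ we have $\ch_{2+k}(\bF)=-\ch_{2+k}(\bI)$, and duality multiplies $\ch_{2+k}(I)$ by $(-1)^k$. This gives the rationality, the denominator and the functional equation.

For $B$ a point, map to homology, cap with $\eta_1\times\cdots\times\eta_m$ and take degrees. This proves Conjecture \ref{conj}(a)--(c). For (d)--(f), take a smooth quasi-projective approximation $B=T/G$ to the classifying space, where $T$ is an open subset of a representation, with free action and complement of large codimension. Apply the result to $(X\times T)/G\to B$, cap with the $\eta_i$, and push forward to $B$. The invariants for a fixed $\tau$ all lie in one degree of $H^*_G(*,\Q)$, so a single approximation computes them for all $n$.\qed

\end{document}
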